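\documentclass[11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{clm}[thm]{Claim}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\fil}{fil}
\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\non}{non}

\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbM}{\mathbb{M}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\fra}{\mathfrak{a}}
\newcommand{\frb}{\mathfrak{b}}
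\newcommand{\frd}{\mathfrak{d}}
\newcommand{\fri}{\mathfrak{i}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\frr}{\mathfrak{r}}
\newcommand{\frs}{\mathfrak{s}}
\newcommand{\rest}{\mathord{\upharpoonright}}

\begin{document}

\title[Higher Almost Disjointness]{Higher Almost Disjointness:\\ the Consistency of $\mathfrak{b}(\kappa)<\mathfrak{a}(\kappa)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the bounding number and the almost disjointness number can differ at a regular uncountable cardinal. Starting from a supercompact cardinal $\kappa$, we obtain models of $\frb(\kappa)=\non(\calM_\kappa)<\fra(\kappa)=2^\kappa$. Here $\fra(\kappa)$ can be arbitrarily large and $\frb(\kappa)$ can be $\kappa^{++}$, the least value which ZFC allows. This answers a question of Raghavan and Shelah.

The proof rests on a preservation theorem for ${<}\kappa$-support iterations of generalized Mathias forcing, which holds at every uncountable $\kappa=\kappa^{<\kappa}$.
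\end{abstract}

\maketitle

\section{Introduction}

An infinite family $\calA\subseteq[\omega]^\omega$ is almost disjoint if any two of its members have finite intersection. The least size of a maximal such family is denoted $\fra$, and the least size of an unbounded family in $({}^\omega\omega,\leq^*)$ is denoted $\frb$; see~\cite{blass} for background. The inequality $\frb\leq\fra$ holds in ZFC. Shelah~\cite{Sh84} proved the consistency of $\aleph_1=\frb<\fra$, and Brendle~\cite{Br98} obtained larger values by iterating Mathias forcing. Later Shelah~\cite{Sh04} used ultrapowers of forcing notions and template iterations to make even the dominating number $\frd$ smaller than $\fra$.

For $\kappa$ regular uncountable one still has $\frb(\kappa)\leq\fra(\kappa)$, but to our knowledge no model separating the two has been found for any such $\kappa$. Blass, Hyttinen and Zhang~\cite{BHZ} examined the obstacles to generalizing the classical constructions, and proved that $\frd(\kappa)=\kappa^+$ implies $\fra(\kappa)=\kappa^+$. Brendle and Brooke-Taylor~\cite{BBT} reworked the argument of~\cite{Br98} with a view to lifting it. Raghavan and Shelah~\cite{RS} then showed that the first classical model has no higher analogue at all, since already $\frb(\kappa)=\kappa^+$ implies $\fra(\kappa)=\kappa^+$. They asked whether $\frb(\kappa)=\kappa^{++}$ implies $\fra(\kappa)=\kappa^{++}$ for every regular uncountable $\kappa$ (see~\cite[Section 4]{RS}).

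The same problem underlies a question of Fischer and Montoya~\cite{FM} on the higher independence number. They observed that $\fri(\kappa)=\kappa^+$ implies $\fra(\kappa)=\kappa^+$ and asked if $\fri(\kappa)<\fra(\kappa)$ is consistent. As $\frb(\kappa)\leq\fri(\kappa)$, a positive answer requires first of all a way to separate $\frb(\kappa)$ from $\fra(\kappa)$. Our main result provides one.

\begin{thm*}
Let $\kappa$ be a supercompact cardinal whose supercompactness is indestructible by ${<}\kappa$-directed closed forcing. Let $\lambda$ and $\nu$ be regular cardinals such that $\kappa^{++}\leq\lambda<\nu=\nu^{<\lambda}$ and $\theta^\kappa<\lambda$ for all $\theta<\lambda$. Then in a cofinality preserving generic extension $\kappa$ is supercompact and
$$\frp(\kappa)=\frb(\kappa)=\non(\calM_\kappa)=\lambda<\fra(\kappa)=2^\kappa=\nu.$$
\end{thm*}

In particular the question of Raghavan and Shelah has a negative answer, and their theorem is optimal:

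\begin{cor*}
If a supercompact cardinal is consistent, then so is the existence of a regular uncountable $\kappa$ with $\frb(\kappa)=\kappa^{++}$ and $\fra(\kappa)=\kappa^{+++}$.
\end{cor*}

To a sequence $\langle A_i:i<\kappa^+\rangle$ of subsets of $\kappa$ we attach the $\kappa$-complete filter generated by \emph{all} sets which almost contain $\kappa^+$ many of the $A_i$. If the $A_i$ lie inside distinct members of an almost disjoint family $\calA$, then this filter contains the complement of every member of $\calA$. Thus, if the filter is proper, the associated Mathias forcing destroys the maximality of $\calA$. We iterate forcing notions of this form with supports of size less than $\kappa$.

Two things have to be proved: that the sequence can be chosen so that its filter is proper, and that the iteration keeps $\frb(\kappa)$ small. Both come from an analysis of the iteration over an elementary submodel $K$ of size less than $\lambda$. We show that densely many conditions can be amalgamated with every condition of the generic filter which lies in $K$, \emph{without lengthening any stem at a coordinate outside $K$} (Lemma~\ref{amalgamation} and Theorem~\ref{density}). The amalgamation is carried out on all coordinates at once, so limit stages of small cofinality need no separate treatment. It follows that the first $\lambda$ Cohen subsets of $\kappa$ remain non-meager, and that properness of the filter can be tested on the sets which have names in $K$. A measure on $\kappa$ then provides a sequence which passes the test.

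Several ingredients have predecessors. The idea of destroying a maximal almost disjoint family by adjoining a limit of a long sequence of its members is due to Shelah~\cite{Sh04}, who obtains the limit from an ultrapower. Properness of our filters is a higher version of the strong Luzin property of Roitman and Soukup~\cite{RoSo}. The inner hulls of Definition~\ref{def_faithful} are related to the rank arguments of Baumgartner and Dordal~\cite{BD}, and Lemma~\ref{reflection} uses a reflection argument in the spirit of Galvin's theorem on normal filters (see~\cite{BHM}). That finite support iterations of small posets keep Cohen reals non-meager goes back to~\cite{JS,Br91}. Our iterands need not be small, since each filter is computed in the full intermediate model. For iterations of generalized Mathias forcing at a supercompact cardinal, see~\cite{BTFFM}.

\medskip
\noindent
\emph{Structure of the paper:} Section~\ref{sec_prelim} recalls the cardinal characteristics involved. In Section~\ref{sec_iteration} we define the filters and the iteration. Section~\ref{sec_faithful} contains the analysis over an elementary submodel, from which we derive two preservation theorems in Section~\ref{sec_preservation}. No large cardinals are used in Sections~\ref{sec_iteration}--\ref{sec_preservation}. The main theorem is proved in Section~\ref{sec_mad}. The last section lists some problems which our construction leaves open, among them the consistency of $\fri(\kappa)<\fra(\kappa)$.

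\section{The Higher Almost Disjointness Number}\label{sec_prelim}

Throughout, $\kappa$ is a regular uncountable cardinal. For $A,B\subseteq\kappa$ we write $A\subseteq^*B$ if $A\setminus B$ is bounded in $\kappa$. A \emph{pseudo-intersection} of a family of subsets of $\kappa$ is an unbounded $A\subseteq\kappa$ such that $A\subseteq^*B$ for all $B$ in the family. The length of $s\in 2^{<\kappa}$ is denoted $|s|$. The space $2^\kappa$ carries the topology generated by the sets $\{x:s\subseteq x\}$ for $s\in2^{<\kappa}$, and a set is \emph{meager} if it is a union of $\kappa$ nowhere dense sets.

\begin{defi} $ $
\begin{enumerate}
\item A family $\calA\subseteq[\kappa]^\kappa$ is \emph{almost disjoint} if any two of its members have bounded intersection. It is \emph{$\kappa$-mad} if moreover $|\calA|\geq\kappa$ and $\calA$ is maximal under inclusion. The least size of a $\kappa$-mad family is $\fra(\kappa)$.
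\item $\frb(\kappa)$ is the least size of a subset of ${}^\kappa\kappa$ which is unbounded under eventual domination.
\item $\non(\calM_\kappa)$ is the least size of a non-meager subset of $2^\kappa$.
\item A family of subsets of $\kappa$ has the \emph{strong intersection property} if each subfamily of size less than $\kappa$ has unbounded intersection. The least size of such a family with no pseudo-intersection is $\frp(\kappa)$.
\end{enumerate}
\end{defi}

The following inequalities are well known.

\begin{lem}\label{folklore}
$\frp(\kappa)\leq\frb(\kappa)\leq\non(\calM_\kappa)$.
\end{lem}
\begin{proof}
Given fewer than $\frp(\kappa)$ functions, let $W$ be a pseudo-intersection of their clubs of closure points. Then $\zeta\mapsto\min(W\setminus(\zeta+1))$ eventually dominates each of them.

The eventually zero elements of $2^\kappa$ form a meager set. For any other $x$ let $n_x(\zeta)$ be the least $\zeta'\geq\zeta$ with $x(\zeta')=1$. For $g\in{}^\kappa\kappa$ and $\beta<\kappa$, the set of $x$ such that $n_x(\zeta)\leq g(\zeta)$ for all $\zeta\geq\beta$ is nowhere dense. So the functions $n_x$ arising from a non-meager set form an unbounded family.
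\end{proof}

Supercompactness will be used only through the following theorem.

\begin{thm}[Laver~\cite{Laver}]\label{laver}
If $\kappa$ is supercompact, then there is a generic extension in which $\kappa$ is supercompact and remains so after any further ${<}\kappa$-directed closed forcing.
\end{thm}

\section{Absorption Filters and the Iteration}\label{sec_iteration}

From now on we assume that $\kappa^{<\kappa}=\kappa$ and we fix regular cardinals $\lambda,\nu$ such that
$$\kappa^{++}\leq\lambda<\nu=\nu^{<\lambda}\quad\hbox{and}\quad\theta^\kappa<\lambda\hbox{ for all }\theta<\lambda.$$

\begin{defi}\label{def_absorb} $ $
\begin{enumerate}
\item A set $Y\subseteq\kappa$ \emph{absorbs} a sequence $\langle A_i:i<\kappa^+\rangle$ of subsets of $\kappa$ if $A_i\subseteq^*Y$ for unboundedly many $i<\kappa^+$.
\item For a set $\calX$ of such sequences, $\fil(\calX)$ consists of all $Y\subseteq\kappa$ for which there are $\theta<\kappa$ and sets $Y_k$ ($k<\theta$), each absorbing some member of $\calX$, with $\bigcap_{k<\theta}Y_k\subseteq Y$. The empty intersection is $\kappa$.
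\item We say that $\fil(\calX)$ is \emph{proper} if all of its members are unbounded.
\end{enumerate}
\end{defi}

Proper or not, $\calF=\fil(\calX)$ is closed under supersets and under intersections of fewer than $\kappa$ sets. The Mathias poset $\bbM(\calF)$ consists of the pairs $(s,Y)\in2^{<\kappa}\times\calF$, where $(t,Z)\leq(s,Y)$ if $s\subseteq t$, $Z\subseteq Y$ and every $\zeta\geq|s|$ with $t(\zeta)=1$ belongs to $Y$. We call $s$ the \emph{stem} of $(s,Y)$. Note that $\fil(\emptyset)=\{\kappa\}$, and so $\bbM(\fil(\emptyset))$ is $\kappa$-Cohen forcing.

By a \emph{nice name} we always mean a nice name for a subset of $\kappa$, that is, a name $\bigcup_{\zeta<\kappa}\{\check\zeta\}\times E_\zeta$ in which every $E_\zeta$ is an antichain.

\begin{defi}\label{def_iteration}
By recursion we define posets $\bbP_\xi$ for $\xi\leq\nu$. For $\xi<\nu$ we also choose, in the ground model $V$, a set $\calX_\xi$ of fewer than $\lambda$ many $\kappa^+$-sequences of nice $\bbP_\xi$-names. We let $\dot\calF_\xi$ be a $\bbP_\xi$-name for $\fil(\calX)$, as computed in $V^{\bbP_\xi}$, where $\calX$ is the set of evaluations of the members of $\calX_\xi$.

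A condition in $\bbP_\xi$ is a function $p$ with $\dom(p)\in[\xi]^{<\kappa}$ such that for each $\eta\in\dom(p)$ we have $p(\eta)=(s^p_\eta,\dot Y^p_\eta)$, where $s^p_\eta\in2^{<\kappa}$ and $\dot Y^p_\eta$ is a nice $\bbP_\eta$-name with $\Vdash_{\bbP_\eta}\dot Y^p_\eta\in\dot\calF_\eta$. We let $q\leq p$ if $\dom(p)\subseteq\dom(q)$ and for each $\eta\in\dom(p)$ the condition $q\rest\eta$ forces that $q(\eta)\leq p(\eta)$ in $\bbM(\dot\calF_\eta)$. Finally, $\bbP=\bbP_\nu$.
\end{defi}

Thus $\bbP$ is the usual dense subset of the ${<}\kappa$-support iteration of the posets $\bbM(\dot\calF_\xi)$, in which all stems are decided. Each $\bbP_\xi$ is a complete suborder of $\bbP$. We will specify the sets $\calX_\xi$ after Corollary~\ref{basic}. All lower bounds which we need are of the following form.

\begin{lem}\label{meets}
Let $\calS\subseteq\bbP_\xi$ have size less than $\kappa$, let $d=\bigcup_{p\in\calS}\dom(p)$ and let $t:d\to2^{<\kappa}$. Suppose that for all $p\in\calS$ and $\eta\in\dom(p)$ we have $s^p_\eta\subseteq t(\eta)$ and
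\begin{itemize}
\item[$(\ast)$] if $\zeta\geq|s^p_\eta|$ and $t(\eta)(\zeta)=1$, then $q\rest\eta\Vdash\zeta\in\dot Y^p_\eta$ for some $q\in\calS$.
\end{itemize}
Let $r$ have domain $d$, let $s^r_\eta=t(\eta)$ and let $\dot Y^r_\eta$ be a nice name for $\bigcap\{\dot Y^p_\eta:p\in\calS,\ \eta\in\dom(p)\}$. Then $r\in\bbP_\xi$ is a lower bound of $\calS$.
\end{lem}
\begin{proof}
Since $\dot\calF_\eta$ is forced to be closed under intersections of fewer than $\kappa$ sets, $r$ is a condition. We show by induction on $\eta$ that $r\rest\eta\leq p\rest\eta$ for all $p\in\calS$. Limit steps are immediate. If the claim holds at $\eta$ and $\eta\in\dom(p)$, then $r\rest\eta$ extends all the conditions $q\rest\eta$ given by $(\ast)$, and so it forces $r(\eta)\leq p(\eta)$.
\end{proof}

We call this $r$ the \emph{meet of $\calS$ with stems $t$}.

\begin{cor}\label{basic}
Each $\bbP_\xi$ is ${<}\kappa$-directed closed, $\kappa^+$-cc and of size at most $\nu$. In particular $\bbP$ preserves cofinalities, adds no sequences of ground model sets of length less than $\kappa$, and forces $\kappa^{<\kappa}=\kappa$ and $2^\kappa\leq\nu$.
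\end{cor}
\begin{proof}
If $\calS$ is directed, then Lemma~\ref{meets} applies with $t(\eta)$ the union of the stems at $\eta$. The lemma also shows that two conditions with the same stems on their common domain are compatible. As $\kappa^{<\kappa}=\kappa$, the $\Delta$-system lemma gives the $\kappa^+$-cc. By induction there are at most $\nu^\kappa=\nu$ conditions and nice names.
\end{proof}

Since $\nu$ is regular, any set of fewer than $\nu$ nice $\bbP$-names consists of $\bbP_\xi$-names for some $\xi<\nu$. As $\nu^{<\lambda}=\nu$, standard bookkeeping allows us to choose the sets $\calX_\xi$ so that:
\begin{itemize}
\item[(B1)] $\calX_\xi=\emptyset$ for all $\xi<\lambda$;
\item[(B2)] every set in $V$ of fewer than $\lambda$ many $\kappa^+$-sequences of nice $\bbP$-names is equal to $\calX_\xi$ for unboundedly many $\xi<\nu$.
\end{itemize}

For a $\bbP$-generic filter $G$ we write $G_\xi=G\cap\bbP_\xi$ and $\calF_\xi=\dot\calF_\xi^G$. We let $w_\xi\in2^\kappa$ be the union of the stems $s^p_\xi$ for $p\in G$, and $W_\xi=\{\zeta:w_\xi(\zeta)=1\}$. If $p\in G$ and $\xi\in\dom(p)$, then
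$$s^p_\xi\subseteq w_\xi\quad\hbox{and}\quad W_\xi\setminus|s^p_\xi|\subseteq(\dot Y^p_\xi)^G.$$
By the usual density argument, if $\calF_\xi$ is proper then $W_\xi$ is a pseudo-intersection of $\calF_\xi$.

\begin{lem}\label{p_large}
$\bbP$ forces $\frp(\kappa)\geq\lambda$.
\end{lem}
\begin{proof}
In $V[G]$ let $\{B_j:j<\theta\}$ have the strong intersection property, where $\theta<\lambda$. There is a sequence $\langle\dot B_j:j<\theta\rangle\in V$ of nice names for these sets. By (B2), some $\calX_\xi$ is the set of constant sequences with values $\dot B_j$, $j<\theta$. Then each $B_j$ is in $\calF_\xi$, and every member of $\calF_\xi$ almost contains the intersection of fewer than $\kappa$ of the $B_j$. So $\calF_\xi$ is proper and $W_\xi$ is a pseudo-intersection of the given family.
\end{proof}

\section{Faithful Conditions and Inner Hulls}\label{sec_faithful}

Fix a sufficiently large regular cardinal $\chi$.

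\begin{defi}
A model $K\prec H(\chi)$ in $V$ is \emph{suitable} if it contains $\kappa,\lambda,\nu$ and the sequences $\langle\bbP_\xi:\xi\leq\nu\rangle$ and $\langle\calX_\xi,\dot\calF_\xi:\xi<\nu\rangle$, it is closed under $\kappa$-sequences, and $K\cap\lambda\in\lambda$.
\end{defi}

Every subset of $H(\chi)$ of size less than $\lambda$ is contained in a suitable model of size less than $\lambda$. Indeed, by our assumptions on $\lambda$ one can close off in $\kappa^+$ steps.

Fix a suitable $K$ for the rest of this section. Every element of $K$ of size less than $\lambda$ is a subset of $K$. In particular, \emph{if $\xi\in K\cap\nu$, then all names occurring in members of $\calX_\xi$ belong to $K$.}

Let $\xi\leq\nu$ be in $K$. By elementarity, conditions in $\bbP_\xi\cap K$ which are compatible in $\bbP_\xi$ are compatible in $\bbP_\xi\cap K$. So a maximal antichain of $\bbP_\xi\cap K$ has size at most $\kappa$, belongs to $K$, and is therefore maximal in $\bbP_\xi$. Thus $\bbP_\xi\cap K$ is a complete suborder of $\bbP_\xi$. Since nice names have size at most $\kappa$, the nice $(\bbP_\xi\cap K)$-names are exactly the nice $\bbP_\xi$-names which belong to $K$.

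\subsection{Inner hulls}

An \emph{outer stem} is a function $\sigma$ with $\dom(\sigma)\in[\nu\setminus K]^{<\kappa}$ and values in $2^{<\kappa}$. The outer stem of $p\in\bbP$ is
$$\out(p)=\langle s^p_\eta:\eta\in\dom(p)\setminus K\rangle.$$
Inclusion between outer stems is inclusion of functions. Thus if $\sigma\subseteq\tau$, then $\tau$ may have more coordinates than $\sigma$, but $\tau(\eta)=\sigma(\eta)$ for all $\eta\in\dom(\sigma)$.

Let $G$ be $\bbP$-generic over $V$. The next definition takes place in $V[G]$. The symbol $\Vdash$ always refers to the forcing relation of $V$.

\begin{defi}\label{def_faithful}
By recursion on $\xi\leq\nu$ we define a set $R_\xi\subseteq\bbP_\xi$ and, for each nice $\bbP_\xi$-name $\dot Y$ and each outer stem $\sigma$, a set $I_\xi(\dot Y,\sigma)\subseteq\kappa$.
\begin{enumerate}
\item A condition $p\in\bbP_\xi$ belongs to $R_\xi$ if for all $\eta\in\dom(p)\cap K$,
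$$s^p_\eta\subseteq w_\eta\quad\hbox{and}\quad W_\eta\setminus|s^p_\eta|\subseteq I_\eta(\dot Y^p_\eta,\out(p)).$$
\item An ordinal $\zeta<\kappa$ belongs to $I_\xi(\dot Y,\sigma)$ if for every $D\in[\nu]^{<\kappa}$ there is $r\in R_\xi$ such that $r\Vdash\zeta\in\dot Y$ and $\out(r)\rest D\subseteq\sigma$.
\end{enumerate}
The conditions in $R=R_\nu$ are said to be \emph{faithful}, and $I_\xi(\dot Y,\sigma)$ is the \emph{inner hull} of $\dot Y$ at $\sigma$. We write $\dot R$ for a name for $R$.
\end{defi}

So $\zeta$ is in the inner hull if a faithful condition can force it into $\dot Y$ using, outside $K$, only stems from $\sigma$ and further coordinates which can be chosen away from any prescribed small set. Note that a faithful condition need not belong to $G$.

Clearly $I_\xi(\dot Y,\sigma)=I_\xi(\dot Y,\sigma\rest\xi)$, and $\sigma\subseteq\tau$ implies $I_\xi(\dot Y,\sigma)\subseteq I_\xi(\dot Y,\tau)$. Moreover $R_\xi=R\cap\bbP_\xi$, and $p\in R$ implies $p\rest\xi\in R$. We use these facts without further mention.

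\begin{lem}\label{inside}
Let $\xi\leq\nu$ be in $K$.
\begin{enumerate}
\item $G_\xi\cap K\subseteq R_\xi$.
\item If $\dot Y\in K$ is a nice $\bbP_\xi$-name, then $\dot Y^G\subseteq I_\xi(\dot Y,\emptyset)$.
\item For every nice $\bbP_\xi$-name $\dot Y$, in $K$ or not, and every outer stem $\sigma$, we have $I_\xi(\dot Y,\sigma)\in V[G_\xi\cap K]$. In fact there is a nice $\bbP_\xi$-name in $K$ which is forced to be equal to this set.
\end{enumerate}
\end{lem}
\begin{proof}
We prove (1) and (2) by induction on $\xi\in K$. Let $p\in G_\xi\cap K$ and $\eta\in\dom(p)$. Then $\eta$ and $\dot Y^p_\eta$ are in $K$, $s^p_\eta\subseteq w_\eta$, and by (2) at $\eta$,
$$W_\eta\setminus|s^p_\eta|\subseteq(\dot Y^p_\eta)^G\subseteq I_\eta(\dot Y^p_\eta,\emptyset).$$
This gives (1). If $\dot Y\in K$ and $\zeta\in\dot Y^G$, then some $q\in G_\xi\cap K$ forces $\zeta\in\dot Y$. Since $q\in R_\xi$ and $\out(q)=\emptyset$, we obtain (2).

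For (3), note that the recursion up to $\xi$ refers only to parameters from $V$ and to $\langle w_\eta:\eta\in K\cap\xi\rangle$. Here we use that $[\nu]^{<\kappa}$ is the same in $V$ and in $V[G]$. By genericity, for $\eta\in K\cap\xi$ the function $w_\eta$ is the union of the stems $s^q_\eta$ with $q\in G_\xi\cap K$. So $I_\xi(\dot Y,\sigma)$ is defined in $V[G_\xi\cap K]$ from $G_\xi\cap K$, by a definition which does not depend on $G$. It therefore has a nice $(\bbP_\xi\cap K)$-name, and this name belongs to $K$.
\end{proof}

\subsection{Amalgamation}

Faithful conditions can be amalgamated without lengthening their stems outside $K$.

\begin{lem}\label{amalgamation}
Let $\xi\leq\nu$.
\begin{enumerate}
\item Let $\calS_0\subseteq R_\xi$ have size less than $\kappa$, suppose that $\sigma=\bigcup_{p\in\calS_0}\out(p)$ is a function, and let $D\in[\nu]^{<\kappa}$. Then $\calS_0$ has a lower bound $r\in R_\xi$ such that $\sigma\subseteq\out(r)$ and $\out(r)\rest D\subseteq\sigma$.
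\item Let $\theta<\kappa$ and let $\dot Y$ and $\dot Y_k$ ($k<\theta$) be nice $\bbP_\xi$-names. Suppose that $p\in R_\xi$ forces $\bigcap_{k<\theta}\dot Y_k\subseteq\dot Y$. Then for every outer stem $\sigma\supseteq\out(p)$,
$$\bigcap_{k<\theta}I_\xi(\dot Y_k,\sigma)\subseteq I_\xi(\dot Y,\sigma).$$
\end{enumerate}
\end{lem}
\begin{proof}
We prove both statements by induction on $\xi$.

(1) We construct sets $\calS_0\subseteq\calS_1\subseteq\dots\subseteq R_\xi$ of size less than $\kappa$ and ordinals $\gamma_0\leq\gamma_1\leq\dots<\kappa$. Throughout the construction, the union of the outer stems of the conditions chosen so far will be a function whose restriction to $D$ is contained in $\sigma$.

Given $\calS_n$, let $\gamma_n$ be the supremum of the lengths of all stems of members of $\calS_n$. There are fewer than $\kappa$ triples $(p,\eta,\zeta)$ with
$$p\in\calS_n,\qquad\eta\in\dom(p)\cap K,\qquad\zeta\in W_\eta,\qquad|s^p_\eta|\leq\zeta<\gamma_n,$$
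and we treat them one after another. When we reach $(p,\eta,\zeta)$, let $E$ be the union of $D$ and the domains of all conditions chosen so far, including those in $\calS_n$. Then $|E|<\kappa$. Since $p$ is faithful, $\zeta\in I_\eta(\dot Y^p_\eta,\out(p))$. So we can choose $q\in R_\eta$ such that
$$q\Vdash\zeta\in\dot Y^p_\eta\quad\hbox{and}\quad\out(q)\rest E\subseteq\out(p).$$
On $E$ the outer stem of $q$ only repeats values of $\out(p)$, and its other coordinates are new and outside $D$. Thus our requirement is maintained. Let $\calS_{n+1}$ consist of $\calS_n$ together with all these conditions $q$.

Let $\calS=\bigcup_{n<\omega}\calS_n$, $\gamma=\sup_{n<\omega}\gamma_n$ and $\tau=\bigcup_{p\in\calS}\out(p)$. As $\kappa$ is regular and uncountable, $|\calS|<\kappa$ and $\gamma<\kappa$. For $\eta\in\bigcup_{p\in\calS}\dom(p)$ let
$$t(\eta)=\begin{cases}w_\eta\rest\gamma&\hbox{if }\eta\in K,\\ \tau(\eta)&\hbox{otherwise.}\end{cases}$$
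By Corollary~\ref{basic}, both $\calS$ and $t$ are in $V$. Requirement $(\ast)$ of Lemma~\ref{meets} is vacuous for $\eta\notin K$ and holds by construction for $\eta\in K$. So the meet $r$ of $\calS$ with stems $t$ is a lower bound of $\calS$. Its outer stem is $\tau$, and we have $\sigma\subseteq\tau$ and $\tau\rest D\subseteq\sigma$.

It remains to check that $r$ is faithful. Let $\eta\in\dom(r)\cap K$. Then $s^r_\eta\subseteq w_\eta$. For every $p\in\calS$ with $\eta\in\dom(p)$,
$$W_\eta\setminus\gamma\subseteq I_\eta(\dot Y^p_\eta,\out(p))\subseteq I_\eta(\dot Y^p_\eta,\tau).$$
Since $\dot Y^r_\eta$ names the intersection of these $\dot Y^p_\eta$, statement (2) at $\eta<\xi$, applied to the empty condition, gives $W_\eta\setminus\gamma\subseteq I_\eta(\dot Y^r_\eta,\tau)$.

\medskip
(2) Let $\zeta\in\bigcap_{k<\theta}I_\xi(\dot Y_k,\sigma)$ and $D\in[\nu]^{<\kappa}$. We may assume that $\dom(\sigma)\subseteq D$. By recursion on $k<\theta$ choose $r_k\in R_\xi$ such that
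$$r_k\Vdash\zeta\in\dot Y_k\quad\hbox{and}\quad\out(r_k)\rest\Big(D\cup\bigcup_{l<k}\dom(r_l)\Big)\subseteq\sigma.$$
If a coordinate outside $K$ is shared by two of the conditions $p$ and $r_k$ ($k<\theta$), then it lies in $\dom(\sigma)$ and both stems are equal to the value of $\sigma$ there. So the union $\tau$ of their outer stems is a function, and $\tau\rest D\subseteq\sigma$. By (1) at $\xi$, these conditions have a lower bound $r\in R_\xi$ with $\out(r)\rest D\subseteq\tau\rest D\subseteq\sigma$. Since $r\Vdash\zeta\in\dot Y$, we are done.
\end{proof}

\subsection{Density of faithful conditions}

So far we have used only that the filters are closed under small intersections. The reason for Definition~\ref{def_absorb} is that absorption passes from a name to its inner hull.

\begin{lem}\label{reflection}
In $V$, let $\xi\leq\nu$ be in $K$, let $\dot Y$ be a nice $\bbP_\xi$-name, and let $\vec A=\langle\dot A_i:i<\kappa^+\rangle$ be a sequence of nice $\bbP_\xi$-names, each of which belongs to $K$. Then there is $\delta=\delta(\xi,\dot Y,\vec A)<\kappa^+$ such that the following holds for every generic $G$. If $r\in R_\xi$ and
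$$r\Vdash\dot A_i\setminus\beta\subseteq\dot Y\quad\hbox{for some }i\geq\delta\hbox{ and }\beta<\kappa,$$
then $I_\xi(\dot Y,\out(r))$ absorbs $\vec A^G=\langle\dot A_i^G:i<\kappa^+\rangle$.
\end{lem}
\begin{proof}
It suffices to find such a $\delta$ in each extension $V[G]$, because by the $\kappa^+$-cc the least one is then forced to be below a fixed ordinal less than $\kappa^+$.

Work in $V[G]$ and write $A_i=\dot A_i^G$. As $\kappa^{<\kappa}=\kappa$, there is $N\prec H(\chi)^{V[G]}$ of size $\kappa$ which is closed under sequences of length less than $\kappa$, includes $\kappa+1$, and contains $\nu$, $K\cap\nu$, $\vec A^G$ and the set $\{(q,\zeta):q\in R_\xi,\ q\Vdash\zeta\in\dot Y\}$. Let $\delta=N\cap\kappa^+$.

Let $r$, $i$ and $\beta$ be as in the statement and put $\rho=\out(r)\rest N$. By the closure of $N$ we have $\rho\in N$, and so $B=I_\xi(\dot Y,\rho)$ is in $N$.

We claim that $A_i\setminus\beta\subseteq B$. Suppose that $\zeta\in A_i\setminus\beta$ is not in $B$. By elementarity this is witnessed by some $D\in[\nu]^{<\kappa}\cap N$, and then $D\subseteq N$. Since $\dot A_i\in K$, some $q\in G_\xi\cap K$ forces $\zeta\in\dot A_i$. By Lemma~\ref{inside}, $q$ is faithful, and $\out(q)=\emptyset$. By Lemma~\ref{amalgamation}(1) there is $r'\in R_\xi$ below $r$ and $q$ with
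$$\out(r')\rest D\subseteq\out(r)\rest D\subseteq\rho.$$
But $r'\Vdash\zeta\in\dot Y$, contrary to the choice of $D$.

The set $\{j<\kappa^+:A_j\setminus\beta\subseteq B\}$ belongs to $N$ and contains $i\geq N\cap\kappa^+$. Hence it is unbounded in $\kappa^+$. Thus $B$ absorbs $\vec A^G$, and so does its superset $I_\xi(\dot Y,\out(r))$.
\end{proof}

\begin{defi}
In the situation of Lemma~\ref{reflection}, a condition $r\in\bbP_\xi$ \emph{certifies} $\dot Y$ for $\vec A$ (at $\xi$) if there are $i\geq\delta(\xi,\dot Y,\vec A)$ and $\beta<\kappa$ such that $r\Vdash\dot A_i\setminus\beta\subseteq\dot Y$.
\end{defi}

This notion is defined in $V$ and is inherited by stronger conditions. If $r\in\bbP_\xi$ forces that $\dot Y$ absorbs $\vec A$, then some extension of $r$ in $\bbP_\xi$ certifies $\dot Y$ for $\vec A$.

\begin{thm}\label{density}
For every $p\in\bbP$ there is $p^*\leq p$ such that $p^*\Vdash\check p^*\in\dot R$.
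\end{thm}
\begin{proof}
We work in $V$. Let $\eta\in K\cap\nu$ and let $\dot Y$ be a nice $\bbP_\eta$-name which is forced to be in $\dot\calF_\eta$. Say that $r\in\bbP_\eta$ \emph{accounts for} $\dot Y$ if there are $\theta<\kappa$, nice $\bbP_\eta$-names $\dot Y_k$ and sequences $\vec A_k\in\calX_\eta$ ($k<\theta$) such that $r$ certifies each $\dot Y_k$ for $\vec A_k$ at $\eta$ and
$$r\Vdash\bigcap_{k<\theta}\dot Y_k\subseteq\dot Y.$$
This makes sense because the names occurring in $\calX_\eta$ belong to $K$. By the definition of $\dot\calF_\eta$ and the ${<}\kappa$-closure of $\bbP_\eta$, the conditions which account for $\dot Y$ form a dense open subset of $\bbP_\eta$.

Using the closure of $\bbP$ we can therefore choose $p=p_0\geq p_1\geq\dots$ such that $p_{n+1}\rest\eta$ accounts for $\dot Y^{p_n}_\eta$ for all $\eta\in\dom(p_n)\cap K$. Let $p'$ be the meet of $\{p_n:n<\omega\}$ whose stems are the unions of the stems of the $p_n$. Collecting the witnesses for all $n$, we see that
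$$p'\rest\eta\hbox{ accounts for }\dot Y^{p'}_\eta\hbox{ for every }\eta\in\dom(p')\cap K.$$

Let $\sigma=\out(p')$. We now strengthen $p'$ without changing its stems. For $\eta\in\dom(p')\cap K$, Lemma~\ref{inside}(3) gives a nice $\bbP_\eta$-name $\dot S_\eta\in K$ for $I_\eta(\dot Y^{p'}_\eta,\sigma)$. By elementarity there is a nice $\bbP_\eta$-name $\dot Z_\eta\in K$ which is forced to be $\dot S_\eta$ if $\dot S_\eta\in\dot\calF_\eta$, and to be $\kappa$ otherwise. Obtain $p^*$ from $p'$ by replacing $\dot Y^{p'}_\eta$, for each such $\eta$, with a nice name for $\dot Y^{p'}_\eta\cap\dot Z_\eta$. Then $p^*$ is a condition, $p^*\leq p'$ and $\out(p^*)=\sigma$.

Let $G$ be generic with $p^*\in G$. We verify clause (1) of Definition~\ref{def_faithful} for $p^*$ by induction on $\eta\in\dom(p^*)\cap K$. By the inductive hypothesis, $p^*\rest\eta\in R_\eta$. This condition accounts for $\dot Y^{p'}_\eta$, say by means of $\dot Y_k$ and $\vec A_k$ ($k<\theta$). By Lemma~\ref{reflection}, each $I_\eta(\dot Y_k,\sigma)$ absorbs $\vec A_k^G$. By Lemma~\ref{amalgamation}(2), the set $S=I_\eta(\dot Y^{p'}_\eta,\sigma)$ satisfies
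$$\bigcap_{k<\theta}I_\eta(\dot Y_k,\sigma)\subseteq S.$$
All of these sets lie in $V[G_\eta]$, by Lemma~\ref{inside}(3). Hence $S\in\calF_\eta$, and so $\dot Z_\eta^G=S$.

Since $p^*\in G$, we have $s^{p^*}_\eta\subseteq w_\eta$ and $W_\eta\setminus|s^{p^*}_\eta|\subseteq S$. Since $\dot Z_\eta\in K$, Lemma~\ref{inside}(2) gives $S\subseteq I_\eta(\dot Z_\eta,\sigma)$. Applying Lemma~\ref{amalgamation}(2) once more, we obtain
$$W_\eta\setminus|s^{p^*}_\eta|\subseteq I_\eta(\dot Y^{p'}_\eta,\sigma)\cap I_\eta(\dot Z_\eta,\sigma)\subseteq I_\eta(\dot Y^{p^*}_\eta,\sigma),$$
as required.
\end{proof}

\section{Preservation Theorems}\label{sec_preservation}

Recall from (B1) that the first $\lambda$ iterands are $\kappa$-Cohen forcing.

\begin{thm}\label{nonmeager}
$\bbP$ forces that $\{w_\alpha:\alpha<\lambda\}$ is not meager. In particular, $\bbP$ forces $\non(\calM_\kappa)\leq\lambda$.
\end{thm}
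\begin{proof}
Let $\dot C_k$ ($k<\kappa$) be names for nowhere dense subsets of $2^\kappa$. Choose names $\dot f_k$ for functions from $2^{<\kappa}$ to $2^{<\kappa}$ such that it is forced that, for all $s$, $\dot f_k(s)$ extends $s$ and has no extension in $\dot C_k$. Let $K$ be a suitable model containing all $\dot f_k$, and let $\alpha\in\lambda\setminus K$. We show that for each $k<\kappa$ the conditions forcing $w_\alpha\notin\dot C_k$ are dense.

Let $p\in\bbP$. Extending $p$, we may assume that $\alpha\in\dom(p)$ and, by Theorem~\ref{density}, that $p\Vdash\check p\in\dot R$. Let $s=s^p_\alpha$ and let $G$ be generic with $p\in G$. The model $K$ contains, and hence includes, a maximal antichain deciding $\dot f_k(s)$. So there are $q\in G\cap K$ and $t\supseteq s$ such that $q\Vdash\dot f_k(s)=t$.

Both $p$ and $q$ are faithful, and $\out(q)=\emptyset$. By Lemma~\ref{amalgamation}(1) there is $r\leq p,q$ with $\out(p)\subseteq\out(r)$. As $\alpha\notin K$, this means that $s^r_\alpha=s$. Since $\dot Y^r_\alpha$ is forced to be $\kappa$, replacing the stem of $r$ at $\alpha$ by $t$ gives an extension of $r$. This extension forces $\dot f_k(s)\subseteq w_\alpha$, and so it forces $w_\alpha\notin\dot C_k$.
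\end{proof}

The second preservation theorem says that properness can be tested in the small model $V[G\cap K]$. The sequence $\vec A$ is not required to be an element of $K$.

\begin{thm}\label{proper}
Let $K$ be suitable and let $\vec A=\langle\dot A_i:i<\kappa^+\rangle\in V$ be a sequence of nice $\bbP$-names, each of which belongs to $K$. Suppose $p\in\bbP$ forces that
$$\{Y\in V[\dot G\cap K]:Y\subseteq\kappa\hbox{ and }Y\hbox{ absorbs }\vec A\}$$
has the strong intersection property. Then $p$ forces that $\fil(\{\vec A\})$, as computed in $V[\dot G]$, is proper.
\end{thm}
\begin{proof}
Suppose not. Then there are $q\leq p$, ordinals $\theta,\gamma<\kappa$ and nice names $\dot Y_k$ ($k<\theta$) such that $q$ forces that each $\dot Y_k$ absorbs $\vec A$ and that $\bigcap_{k<\theta}\dot Y_k\subseteq\check\gamma$. By the closure of $\bbP$ we may assume that $q$ certifies each $\dot Y_k$ for $\vec A$ at $\nu$. By Theorem~\ref{density} we may also assume that $q\Vdash\check q\in\dot R$.

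Let $G$ be generic with $q\in G$ and let $\sigma=\out(q)$. The sets $I_\nu(\dot Y_k,\sigma)$ belong to $V[G\cap K]$ by Lemma~\ref{inside}(3), and they absorb $\vec A^G$ by Lemma~\ref{reflection}. So some $\zeta\geq\gamma$ belongs to all of them. By Lemma~\ref{amalgamation}(2), $\zeta\in I_\nu(\check\gamma,\sigma)$. In particular some condition forces $\zeta\in\check\gamma$, which is absurd.
\end{proof}

\section{Destroying $\kappa$-mad Families}\label{sec_mad}

We now use a measure on $\kappa$ to find, inside a given $\kappa$-mad family, a sequence to which Theorem~\ref{proper} applies.

\begin{lem}\label{measure}
If $\kappa$ is measurable and $\calA$ is $\kappa$-mad, then there is a $\kappa$-complete nonprincipal ultrafilter $\calU$ on $\kappa$ with $\calU\cap\calA=\emptyset$.
\end{lem}
\begin{proof}
Choose distinct $Z_k\in\calA$ for $k<\kappa$. Let $\calU_*$ and $\calU_k$ ($k<\kappa$) be $\kappa$-complete nonprincipal ultrafilters on $\kappa$ with $Z_k\in\calU_k$. Then
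$$\calU=\{Y\subseteq\kappa:\{k<\kappa:Y\in\calU_k\}\in\calU_*\}$$
is a $\kappa$-complete nonprincipal ultrafilter. By almost disjointness, a member of $\calA$ belongs to $\calU_k$ for at most one $k$, and so it is not in $\calU$.
\end{proof}

\begin{thm}\label{a_large}
If $\bbP$ forces that $\kappa$ is measurable, then $\bbP$ forces $\fra(\kappa)\geq\nu$.
\end{thm}
\begin{proof}
Suppose not. Then there are $p\in\bbP$, a name $\dot\calA$, a cardinal $\theta<\nu$ and nice names $\dot Z_j$ ($j<\theta$) such that $p$ forces that $\dot\calA=\{\dot Z_j:j<\theta\}$ is $\kappa$-mad. Let $\dot\calU$ be a name which $p$ forces to be an ultrafilter as in Lemma~\ref{measure}.

In $V$ choose suitable models $K_i$ ($i<\kappa^+$) of size less than $\lambda$ such that $p,\dot\calA,\dot\calU\in K_0$ and $K_j\in K_i$ whenever $j<i$. These models form an elementary chain. Their union $K$ is suitable, because the chain has length $\kappa^+$ and $\lambda>\kappa^+$ is regular.

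Fix $i<\kappa^+$. In any extension by a generic filter containing $p$, the members of $\calU$ which have a nice name in $K_i$ form a family of size less than $\lambda$ with the strong intersection property. By Lemma~\ref{p_large} this family has a pseudo-intersection, which by maximality meets some member of $\calA$ in an unbounded set. Hence there are nice names $\dot A_i$ and $\dot B_i$ such that $p$ forces:
\begin{itemize}
\item[(a)] $\dot B_i\in\dot\calA$ and $\dot A_i$ is an unbounded subset of $\dot B_i$;
\item[(b)] $\dot A_i\subseteq^*Y$ for every $Y\in\dot\calU$ which has a nice name in $K_i$.
\end{itemize}
By elementarity we can choose $\dot A_i,\dot B_i\in K_{i+1}$. Let $\vec A=\langle\dot A_i:i<\kappa^+\rangle$, and note that $\vec A\in V$.

Let $G$ be any generic filter with $p\in G$. We drop the dots to denote evaluations.

\begin{clm}\label{claim_proper}
In $V[G]$, $\fil(\{\vec A^G\})$ is proper.
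\end{clm}
\begin{proof}
Let $Y\in V[G\cap K]$ be a subset of $\kappa$ which is not in $\calU$. Then $\kappa\setminus Y\in\calU$ has a nice name in $K$, and so in some $K_j$. By (b), $A_i\subseteq^*\kappa\setminus Y$ for all $i\geq j$. As the $A_i$ are unbounded, $Y$ does not absorb $\vec A^G$.

Thus all sets in $V[G\cap K]$ which absorb $\vec A^G$ belong to $\calU$, and so they form a family with the strong intersection property. Since this holds for every generic filter containing $p$, Theorem~\ref{proper} applies.
\end{proof}

\begin{clm}\label{claim_absorb}
For every $Z\in\calA$, the set $\kappa\setminus Z$ absorbs $\vec A^G$.
\end{clm}
\begin{proof}
If $Z$ is different from all $B_i$, then by (a) we have $A_i\subseteq^*\kappa\setminus Z$ for all $i$. If $Z=B_j$, then $\kappa\setminus Z$ belongs to $\calU$ and has a nice name in $K_{j+1}$. In this case (b) gives $A_i\subseteq^*\kappa\setminus Z$ for all $i>j$.
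\end{proof}

By (B2) there is $\xi<\nu$ such that $\calX_\xi=\{\vec A\}$ and all $\dot Z_j$ are $\bbP_\xi$-names. Absorption is absolute between $V[G_\xi]$ and $V[G]$. So $\calF_\xi$ is contained in the filter of Claim~\ref{claim_proper} and is proper. By Claim~\ref{claim_absorb}, it contains $\kappa\setminus Z$ for every $Z\in\calA$. Therefore $W_\xi$ is an unbounded set which has bounded intersection with every member of $\calA$. This contradicts the maximality of $\calA$.
\end{proof}

We can now prove the results stated in the introduction.

\begin{thm}\label{main}
Let $\kappa$ be a supercompact cardinal whose supercompactness is indestructible by ${<}\kappa$-directed closed forcing, and let $\lambda,\nu$ be as in Section~\ref{sec_iteration}. Then $\bbP$ preserves cofinalities and forces that $\kappa$ is supercompact and
$$\frp(\kappa)=\frb(\kappa)=\non(\calM_\kappa)=\lambda<\fra(\kappa)=2^\kappa=\nu.$$
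\end{thm}
\begin{proof}
By Corollary~\ref{basic}, cofinalities are preserved, $\kappa$ remains supercompact and $2^\kappa\leq\nu$. Lemmas~\ref{folklore} and~\ref{p_large} and Theorem~\ref{nonmeager} give
$$\lambda\leq\frp(\kappa)\leq\frb(\kappa)\leq\non(\calM_\kappa)\leq\lambda.$$
By Theorem~\ref{a_large}, $\nu\leq\fra(\kappa)\leq2^\kappa$.
\end{proof}

\begin{cor}
If a supercompact cardinal is consistent, then so is the existence of a supercompact $\kappa$ with $\frb(\kappa)=\kappa^{++}$ and $\fra(\kappa)=\kappa^{+++}$.
\end{cor}
\begin{proof}
Make $\kappa$ indestructible by Theorem~\ref{laver}. Then add a Cohen subset of $\kappa^+$, followed by a Cohen subset of $\kappa^{++}$. This forcing is ${<}\kappa$-directed closed, so $\kappa$ remains indestructibly supercompact, and now $2^\kappa=\kappa^+$ and $2^{\kappa^+}=\kappa^{++}$. Apply Theorem~\ref{main} with $\lambda=\kappa^{++}$ and $\nu=\kappa^{+++}$.
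\end{proof}

In the same ground model one can keep $\lambda=\kappa^{++}$ and take $\nu=(\mu^{\kappa^+})^+$ for any infinite cardinal $\mu$. Thus $\frb(\kappa)=\kappa^{++}$ puts no bound on $\fra(\kappa)$.

\section{Concluding Remarks and Questions}\label{sec_questions}

It is instructive to see where the construction meets the theorem of Raghavan and Shelah. Lemma~\ref{reflection} needs sequences of length greater than $\kappa$. A suitable model has to contain all terms of these sequences, so it has size at least $\kappa^+$. To be sure of a Cohen coordinate outside the model in Theorem~\ref{nonmeager}, we then need $\lambda\geq\kappa^{++}$.

Measurability was used only to produce the sequence $\vec A$ in Theorem~\ref{a_large}. However, the model of Theorem~\ref{main} does require large cardinals. In it, given fewer than $\lambda$ subsets of $\kappa$, a measure chooses each set or its complement, and a pseudo-intersection of the chosen sets is split by none of them. So the splitting number $\frs(\kappa)$ is at least $\kappa^{++}$, which has large cardinal strength by a theorem of Zapletal~\cite{Zap}.

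\begin{question}
Is $\frb(\omega_1)<\fra(\omega_1)$ consistent? Does the existence of a regular uncountable $\kappa$ with $\frb(\kappa)<\fra(\kappa)$ have large cardinal strength?
\end{question}

By (B2), our iteration adds Cohen subsets of $\kappa$ at unboundedly many stages. Hence the dominating and reaping numbers $\frd(\kappa)$ and $\frr(\kappa)$ are equal to $\nu$ in the final model. Since $\frr(\kappa)\leq\fri(\kappa)$ (see~\cite{FM}), the same is true of $\fri(\kappa)$. So the following, whose second part is the question of Fischer and Montoya, is not settled here.

\begin{question}
Is $\frd(\kappa)<\fra(\kappa)$ consistent for some regular uncountable $\kappa$? Is $\fri(\kappa)<\fra(\kappa)$?
\end{question}

Finally, our method destroys all $\kappa$-mad families of size less than $2^\kappa$.

\begin{question}
Is $\frb(\kappa)<\fra(\kappa)<2^\kappa$ consistent for some regular uncountable $\kappa$?
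\end{question}

\end{document}
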